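\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\Pf{\operatorname{Pf}}
\def\sgn{\operatorname{sgn}}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\lo{\underline X}
\def\hi{\overline X}
\def\hf{\tfrac12}
\def\fa{\mathfrak a}
\def\up{{i^{\uparrow}}}
\def\dn{{i^{\downarrow}}}

\begin{document}

\title[Local statistics of symmetric rhombus tilings]{Local statistics of symmetric\\ rhombus tilings of an arbitrary region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A vertically symmetric rhombus tiling of a region is a tiling of its left half with a free boundary. We determine the local statistics of a random such tiling at that boundary. For arbitrary simply connected regions, at every liquid point of the axis, they converge to an explicit Pfaffian process which depends only on the slope of the limit shape. In particular, a single rhombus has the same limiting probability as in an unrestricted tiling, while a pair of rhombi in general does not. For generic polygons, we prove that the fluctuations where the arctic curve crosses the axis are those of the largest eigenvalues of the Gaussian Orthogonal Ensemble. Both results come from an exact description of two independent symmetric tilings by random walks reflected between nonintersecting paths.
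\end{abstract}

\maketitle

\section{Introduction}

The rhombus tilings of a hexagon are the boxed plane partitions which MacMahon~\cite{MacM} counted more than a century ago. He also predicted the number of symmetric ones, and Andrews~\cite{And} confirmed the prediction. This paper is about the same symmetry in a general region, and about what a typical symmetric tiling looks like close to the axis.

Draw the unit triangular lattice with one family of lines vertical. A \textit{region} is a finite union of unit triangles which is homeomorphic to a closed disc, and a \textit{tiling} is a partition of it into rhombi made of two unit triangles. All our regions have at least one tiling, and random tilings are uniformly distributed. A region is \textit{symmetric} if it is invariant under reflection in a vertical lattice line $\ell$. A vertically symmetric tiling of such a region amounts to a tiling of its left half in which $\ell$ is a \textit{free boundary}, meaning that rhombi may stick out halfway across it.

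We use coordinates $(t,x)$ in which the vertical lattice lines, or \textit{columns}, are given by $t\in\mathbb Z$, the line $\ell$ is $t=0$, and $x$ is the usual vertical coordinate. The midpoints of the vertical unit edges are called \textit{sites}. A rhombus with two vertical sides joins two sites by a \textit{step} $(1,\pm\frac12)$, and the steps of a tiling link up into nonintersecting paths. The sites on these paths are \textit{occupied}. The others are \textit{vacant}; they are the centers of the \textit{horizontal} rhombi. The \textit{height function} is defined on the lattice vertices and increases by $1$ whenever a path is crossed downwards. Its boundary values do not depend on the tiling.

A sequence of regions $R_N$ is called \textit{convergent} if $N^{-1}R_N$ tends to a bounded simply connected domain with piecewise smooth simple boundary, and the boundary heights, divided by $N$, converge as well. This is the setting of~\cite{Agg}. For tilings without symmetry, the local picture is then well understood. Part~(i) below is due to Cohn, Kenyon and Propp~\cite{CKP}, and part~(ii), which they predicted, to Aggarwal~\cite{Agg}.

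\begin{thm}\label{thm:known}
Let $R_N$ be a convergent sequence of regions.

\textit{(i)} The rescaled height function of a random tiling of $R_N$ converges uniformly, in probability, to a limit shape $H$. This is the unique maximizer, for the given boundary values, of the integral of a certain concave function of $\nabla H$.

\textit{(ii)} Let $v$ be a liquid point, that is, an interior point near which $H$ is $C^1$ and at which the three rhombus frequencies encoded by $\nabla H$ are positive. If $v_N/N\to v$, then a random tiling of $R_N$, seen from $v_N$, converges in distribution to the translation invariant ergodic Gibbs measure of slope $\nabla H(v)$.
\end{thm}

The set of liquid points is bounded by the \textit{arctic curve}. For generic polygons, Aggarwal and Huang~\cite{AH1} showed that the paths near this curve converge to the Airy line ensemble, and so fluctuate like the largest eigenvalues of the Gaussian Unitary Ensemble (GUE).

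Much less is known at a free boundary. Ciucu and Krattenthaler~\cite{CK} computed the interaction of a triangular gap with the free boundary of a half hexagon. Kasraoui and Krattenthaler~\cite{KK} found the probability that a symmetric tiling of a hexagon contains the central rhombus. They discovered that it agrees with the corresponding probability for all tilings, exactly for one parity of the side lengths and asymptotically for the other, and they singled out this coincidence for further study. Panova~\cite{Pan} obtained the limit shape of the half hexagon and its statistics near a turning point. Pfaffian statistics, and edge fluctuations governed by the Gaussian Orthogonal Ensemble (GOE), are known for solvable models such as random involutions~\cite{BaR} and free boundary Schur processes~\cite{BBNV}. Each of these results rests on exact formulas for a particular model. Byun~\cite{Byun} gave a reflection principle for the number of tilings of a large family of regions with a free boundary, but we know of no local limit theorem at the free boundary of a general region.

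Our purpose is to supply such theorems, in the bulk and at the edge. Let $0<\rho<1$ and $c=c(\theta)=2\cos(\theta/2)$. For sites $u=(-s,x)$ and $u'=(-s',x')$ with $s,s'\ge0$, put $r=x'-x$ and define
\begin{align}
\begin{split}\label{eq:kernel}
S(u,u')&=\begin{cases}
\displaystyle\frac1\pi\int_0^{\pi\rho}c^{s-s'}\cos(r\theta)\,d\theta,&s\le s',\\[3mm]
\displaystyle-\frac1\pi\int_{\pi\rho}^{\pi}c^{s-s'}\cos(r\theta)\,d\theta,&s>s',
\end{cases}\\
I(u,u')&=\frac1\pi\int_{\pi\rho}^{\pi}c^{s+s'}\cot(\theta/2)\sin(r\theta)\,d\theta,\\
D(u,u')&=\frac1\pi\int_0^{\pi\rho}c^{-s-s'}\tan(\theta/2)\sin(r\theta)\,d\theta.
\end{split}
\end{align}
A kernel of this type appears in~\cite[Section~5]{BBNV} for symmetric plane partitions weighted by volume. Our first main result says that it is universal.

\begin{thm}\label{thm:bulk}
Let $R_N$ be a convergent sequence of symmetric regions, let $v$ be a liquid point on $\ell$, and let $\rho=-\partial_xH(v)$. Let $v_N$ be sites on $\ell$ with $v_N/N\to v$. Then the left half of a random vertically symmetric tiling of $R_N$, seen from $v_N$, converges in distribution to a measure $\nu_\rho$ which depends only on $\rho$. Under $\nu_\rho$, distinct sites $u_1,\dots,u_m$ are all occupied with probability
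\begin{equation}\label{eq:Pf}
\underset{1\le i,j\le m}{\Pf}
\begin{pmatrix} I(u_i,u_j)&S(u_i,u_j)\\-S(u_j,u_i)&-D(u_i,u_j)\end{pmatrix}.
\end{equation}
\end{thm}

For $\beta=1,2$, let $w_1>\dots>w_n$ have density proportional to
\begin{equation}\label{eq:gauss}
\prod_{i<j}(w_i-w_j)^\beta\prod_ie^{-\beta w_i^2/2}.
\end{equation}
As $n\to\infty$, the variables $\sqrt2\,n^{1/6}(w_i-\sqrt{2n})$ converge jointly to points $\fa^{(\beta)}_1>\fa^{(\beta)}_2>\cdots$ tending to $-\infty$ (see~\cite{RRV,TW}). The law of $\fa^{(\beta)}_1$ is the Tracy--Widom distribution $F_\beta$; the case $\beta=1$ is the GOE, and $\beta=2$ is the GUE. Write $Y_1>Y_2>\cdots$ for the paths which cross $\ell$ in a random tiling of a symmetric region, and $X_1>X_2>\cdots$ for those in a random vertically symmetric tiling. Our second main result says that GUE fluctuations for $Y$ force GOE fluctuations for $X$, with the same centering and scaling.

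\begin{thm}\label{thm:edge}
Let $R_N$ be symmetric regions, let $(0,y_N)\in R_N$, and let $\tau_N\to\infty$. Suppose that the distance from $(0,y_N)$ to the boundary of $R_N$, divided by $\tau_N$, tends to infinity. Suppose also that, for each fixed $i\ge1$ and real $t$,
\begin{equation}\label{eq:hyp}
\sqrt{8/\tau_N}\,\big(Y_i(t\tau_N)-y_N\big)+t^2\longrightarrow\fa_i^{(2)}\quad\text{in distribution.}
\end{equation}
Then the variables $\sqrt{8/\tau_N}\,(X_i(0)-y_N)$, $i\ge1$, converge jointly in distribution to the points $\fa^{(1)}_i$.
\end{thm}

By Theorem~\ref{thm:bulk}, the asymptotic form of the coincidence found in~\cite{KK} has nothing to do with the hexagon or with its center. It also stops at one rhombus.

\begin{cor}\label{cor:one}
In the situation of Theorem~\ref{thm:bulk}, a rhombus in a fixed position relative to $v_N$ has the same limiting probability in a vertically symmetric tiling as in an unrestricted one. This probability is $1-\rho$ if the rhombus is horizontal, and $\rho/2$ otherwise. For two adjacent horizontal rhombi on $\ell$, the two limits are, respectively,
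\[
1-\rho-\frac{\sin\pi\rho}{\pi}\qquad\text{and}\qquad(1-\rho)^2-\frac{\sin^2\pi\rho}{\pi^2}.
\]
\end{cor}

Some hypothesis like~\eqref{eq:hyp} is needed at the edge, because a microscopic change of the boundary can alter the edge statistics even of unrestricted tilings (see~\cite[Section~1]{AH1}). For polygons it is known to hold. Call a polygon with sides in the lattice directions \textit{generic} if it satisfies the assumption of~\cite{AH1}, which excludes four degenerate configurations of the arctic curve, such as tacnodes.

\begin{cor}\label{cor:polygon}
Let $P$ be a generic symmetric polygon, and let $R_N=NP$. Suppose that the arctic curve crosses $\ell$ at an interior point $(0,y_0)$, near which it has the form $x=y_0-\kappa t^2+O(t^3)$ with $\kappa>0$, and that the part of $\ell$ above this point lies in a frozen region of horizontal rhombi. Then the variables
\[
4\,(\kappa/N)^{1/3}\big(X_i(0)-Ny_0\big),\qquad i\ge1,
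\]
converge jointly to the points $\fa_i^{(1)}$. In particular, the first of them has the limit law $F_1$. For the hexagon centered at the origin with vertical sides $b$ and other sides $a$, this holds with $y_0=\frac12\sqrt{b(2a+b)}$ and $\kappa=y_0/(2a^2)$.
\end{cor}

The proofs study two independent symmetric tilings at once. In Section~\ref{sec:paths} we describe their superposition by a family $B$ of nonintersecting paths which runs through the axis, together with random walks reflected between the paths of $B$. Near the axis, $B$ behaves as an ordinary random tiling. This construction combines two known ideas. One is the superposition identity for orthogonal ensembles, see Forrester and Rains~\cite{FR}, to which the identity of~\cite{Byun} is closely related. The other is the interlacing dynamics of Warren~\cite{War} and of Borodin and Ferrari~\cite{BF}. For Gaussian ensembles, a link between the two was noted in~\cite[Section~3.11]{AOW}. Our task is to make them work for an arbitrary boundary. Theorems~\ref{thm:bulk} and~\ref{thm:edge} are proved in Sections~\ref{sec:bulk} and~\ref{sec:edge}, using two lemmas whose proofs are given in Section~\ref{sec:aux}. The corollaries are derived in Section~\ref{sec:cor}.

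\section{Vertically symmetric tilings, nonintersecting lattice paths and reflected walks}\label{sec:paths}

Throughout this section, $R$ is a fixed symmetric region with left half $F$.

\subsection{Vertically symmetric tilings and nonintersecting lattice paths}
Let $\F$ be the set of path families in $t\le0$ which come from vertically symmetric tilings of $R$. A path starts on a vertical edge of the boundary of $R$. We call it \textit{short} if it ends on such an edge, and \textit{long} if it ends on $\ell$. Any family of disjoint paths which uses these boundary edges, has its other ends on $\ell$, and has all its rhombi in $F$, belongs to $\F$. The unrestricted tilings of $R$ correspond to the pairs $(Y,Y')\in\F^2$ with the same end points on $\ell$.

Any two tilings of $R$ are connected by flips of three rhombi~\cite{Thu}. In the left half, a flip moves at most one point of one path, by one unit. We may therefore label the paths so that path $i$ has the same time interval $[t_i,t_i']$ in all members of $\F$. We give the labels $1,\dots,n$ to the long paths, from top to bottom. The vertical order of the paths present in a column is also the same in all members, and we call a family with this order \textit{ordered}.

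The pointwise minimum and maximum of two members of $\F$ are again members. So $\F$ has a least element $\lo$ and a greatest element $\hi$. By connectivity, each site between $\lo_i(t)$ and $\hi_i(t)$ is visited by path $i$ of some member. Hence the rhombi of any path between $\lo_i$ and $\hi_i$ lie in $F$, and
\begin{equation}\label{eq:F}
\F=\{X:\ X\text{ is an ordered family of paths and }\lo\le X\le\hi\}.
\end{equation}
At the start of a path, and at the end of a short path, we have $\lo_i=\hi_i$. In such a column, the bounds in~\eqref{eq:F} alone put path $i$ on the correct side of all other paths.

A set of sites of the form
\[
\Delta=\{(t,x):\ t\le0,\ |x-y|\le(M+t)/2\}
\]
is called a \textit{cone} of size $M$ if all sites within distance $1$ of it are interior points of $R$. A path which visits $\Delta$ never leaves it, and is therefore long. Thus short paths avoid $\Delta$. By connectivity, the side on which a short path passes a given column of $\Delta$ is the same in all members of $\F$.

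\subsection{Pairs of tilings and interlacing end points}
For $X,X'\in\F$, let $X+X'$ be the multiset union of their steps. It determines how often each site is occupied. Let $2k(X,X')$ be the number of sites on $\ell$ which are occupied exactly once. A pair $(A,C)\in\F^2$ \textit{interlaces} if
\[
A_1(0)\ge C_1(0)\ge A_2(0)\ge\dots\ge A_n(0)\ge C_n(0).
\]

\begin{lem}\label{lem:switch}
Choose an interlacing pair $(A,C)$ with probability proportional to $2^{k(A,C)}$. Then $A+C$ has the same distribution as $X+X'$, where $X$ and $X'$ are independent and uniform in $\F$.
\end{lem}

\begin{proof}
Regard the unit triangles of $F$ as the vertices of a planar bipartite graph, and the rhombi contained in $F$ as its edges. A member of $\F$ is then a matching which covers every vertex except the triangles next to the vacant sites on $\ell$. Knowing $X+X'$ is the same as knowing the union of the two matchings. This union consists of double edges, some number $m$ of cycles, and $k=k(X,X')$ arcs which join the singly occupied sites on $\ell$ in pairs. It can be split into two members of $\F$ in $2^{m+k}$ ways.

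The two ends of an arc lie in the same color class. So an arc has even length, and its ends are occupied in different members. Number the singly occupied sites from the top. Since arcs do not cross, each joins an odd-numbered site to an even-numbered one. A splitting $(A,C)$ interlaces exactly when $A$ receives the odd-numbered sites. This fixes the splitting of every arc and leaves $2^m$ choices, of total weight $2^{m+k}$.
\end{proof}

\subsection{Interlacing end points and reflected walks}
Let $Z^-<Z^+$ be two paths with steps $(1,\pm\frac12)$ which run through lattice vertices instead of sites. A \textit{reflected walk} between them is a path through sites which obeys
\begin{equation}\label{eq:walk}
A(t+1)=\min\big\{Z^+(t+1)-\hf,\ \max\{Z^-(t+1)+\hf,\ A(t)+\xi_t\}\big\},
\end{equation}
where the \textit{coins} $\xi_t$ are independent and uniform in $\{\pm\frac12\}$. We allow $Z^+=\infty$. If $Z^-(t)<A(t)<Z^+(t)$, then $Z^-(t+1)\le A(t)\le Z^+(t+1)$. When the last two inequalities are strict, the walk follows its coin. When one is an equality, the step is \textit{forced} away from that barrier. In either case the walk stays strictly between the barriers.

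Call a triple $(A,B,C)$ of path families in $t\le0$ \textit{admissible} if
\begin{enumerate}
\item[(a)] $A$, $B+\frac12$ and $C$ belong to $\F$;
\item[(b)] $B_i(t)<A_i(t)$, and $A_j(t)<B_i(t)$ whenever path $j$ is below path $i$ in column~$t$;
\item[(c)] $C_i(0)=B_i(0)\pm\frac12$ for $1\le i\le n$.
\end{enumerate}
By (c), we can continue the long paths of $B$ to the right of $\ell$ by setting
\begin{equation}\label{eq:continue}
B_i(t)=C_i(1-t),\qquad t\ge1.
\end{equation}

A \textit{slot} is a pair $(i,t)$ with $t_i\le t<t_i'$. For a slot $(i,t)$, let $\up$ and $\dn$ be the nearest paths above and below path $i$ among those which also have a slot at time $t$. If there is none, put $B_\up=\infty$, respectively $A_\dn=-\infty$. Define
\begin{align*}
\alpha&=\#\big\{\text{slots }(i,t):\ B_i(t+1)\in\{A_i(t),A_\dn(t)\}\big\},\\
\gamma&=\#\big\{\text{slots }(i,t):\ A_\dn(t)<B_i(t+1)=\lo_i(t)-1\big\}.
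\end{align*}
From now on, $(A,B,C)$ is an admissible triple chosen with probability proportional to $2^{\alpha+\gamma}$.

\begin{prop}\label{prop:coupling}
The pair $(A,C)$ has the distribution of Lemma~\ref{lem:switch}. In particular, $A+C$ is distributed as the superposition of two independent random vertically symmetric tilings.
\end{prop}

\begin{proof}
Fix $A$ and $C$, and build $B$ column by column from right to left. In column $0$ we need $B_i(0)=C_i(0)\pm\frac12$ strictly between $A_{i+1}(0)$ and $A_i(0)$, where $A_{n+1}(0)$ is read as $-\infty$. There are $2^{k(A,C)}$ choices if $(A,C)$ interlaces, and none otherwise. At the end of a short path, $B_i=A_i-\frac12$ is prescribed and satisfies~(b).

For a slot $(i,t)$, we have to choose $B_i(t)=B_i(t+1)\pm\frac12$ so that
\[
A_\dn(t)<B_i(t)<A_i(t)\qquad\text{and}\qquad B_i(t)\ge\lo_i(t)-\hf.
\]
By~\eqref{eq:F} and the remark following it, these conditions imply (a) and (b) in column $t$. From (a) and (b) in column $t+1$ we get
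\[
\max\{A_\dn(t),\,\lo_i(t)-1\}\le B_i(t+1)\le A_i(t).
\]
The upper choice is forbidden exactly when the second inequality is an equality, and the lower choice exactly when the first is. The two cannot happen together. So either the slot offers two choices and adds nothing to $\alpha+\gamma$, or it offers one choice and adds $1$. The total weight of all $B$ is therefore $2^{k(A,C)}$ times $2$ to the number of slots.
\end{proof}

We shall use two further properties of the triple. The first compares it with the left half $Y$ of a random unrestricted tiling of $R$. We write $\preceq$ for stochastic domination.

\begin{lem}\label{lem:compare}
Suppose that the long paths $i$ and $i+1$ are present in column $t\le0$. If $Z$ is any of $A_{i+1}(t)$, $B_i(t)-\frac12$ and $C_i(t)$, then $Y_{i+1}(t)\preceq Z\preceq Y_i(t)$.
\end{lem}

The second describes the triple inside a cone $\Delta$. Let $1\le p\le q<n$ and $T\ge1$ be integers. With the identification~\eqref{eq:continue}, let $\G$ be generated by all values of $A$, $B$ and $C$ except
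\begin{equation}\label{eq:free}
B_i(t)\quad(p\le i\le q,\ |t|<T),\qquad A_i(t)\quad(p\le i\le q+1,\ -T<t\le0).
\end{equation}
Let $\Omega\in\G$ be the event that $A_p$ is in $\Delta$ at time $-T$, and that, for $\max\{p-1,1\}\le i\le q+1$, the path $C_i$ is in $\Delta$ at time $-T$ and the path $B_i+\frac12$ has made an up step inside $\Delta$ by that time. We put $B_0=\infty$.

\begin{lem}\label{lem:local}
On $\Omega$, the conditional distribution given $\G$ is as follows. On $[-T,T]$, the paths $B_p,\dots,B_q$ are uniformly distributed among the nonintersecting families with the given end points which lie between $B_{q+1}$ and $B_{p-1}$. Given these, the paths $A_i$, $p\le i\le q+1$, are independent reflected walks on $[-T,0]$ between $B_i$ and $B_{i-1}$.
\end{lem}

\section{Proof of Theorem~\ref{thm:bulk}}\label{sec:bulk}

Let $X$ be uniform in $\F$ for the region $R_N$, and let $E$ be a finite set of steps in a fixed position relative to $v_N$. By Proposition~\ref{prop:coupling},
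\begin{equation}\label{eq:square}
\PP(E\subseteq X)^2=\PP(E\subseteq A\text{ and }E\subseteq C).
\end{equation}
In Sections~\ref{sec:b1} and~\ref{sec:b2} we show that the right-hand side has a limit which depends only on $E$ and $\rho$. By inclusion--exclusion, this gives the convergence to a measure $\nu_\rho$. In Section~\ref{sec:b3} we compute $\nu_\rho$ from one example.

By symmetry $\partial_tH(v)=0$, so the rhombus frequencies at $v$ are $1-\rho$, $\rho/2$ and $\rho/2$. Let $\mu_\rho$ be the Gibbs measure with this slope.

\subsection{$B$ converges locally to $\mu_\rho$}\label{sec:b1}
Take a cone $\Delta$ of size proportional to $N$ with its base centered at $v_N$. Near $v$, the level lines $H=H(v)+u$ are graphs $x=\Gamma_u(t)$ of even functions with slope close to $0$. The paths of a tiling are the level lines of its height function, and those which visit $\Delta$ are long. Thus Theorem~\ref{thm:known}(i) provides $\delta>0$ and integers $m_N$ such that, in probability,
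\begin{equation}\label{eq:lln}
Y_{m_N+i}(t)=N\Gamma_{i/N}(t/N)+o(N),\qquad|i|,|t|\le3\delta N.
\end{equation}
We take $\delta$ so small that these curves are well inside $\Delta$ for $t\le0$. By Lemma~\ref{lem:compare} and~\eqref{eq:continue}, the same estimate holds for $B$, and for $A$ and $C$ when $t\le0$. It is uniform in $i$ and $t$, because the paths are ordered and Lipschitz. Let $T=\lfloor\delta N\rfloor$, $p=m_N-T$ and $q=m_N+T$. Then $\PP(\Omega)\to1$, and we condition on $\Omega$.

Near $v_N$, the paths of $B$ define a tiling of the triangular lattice shifted by half a unit. Let $\Pi_N$ be a regular hexagon of that lattice with side $\lfloor\varepsilon N\rfloor$, centered next to $v_N$. For small $\varepsilon$ it lies in $|t|<T$ and, with probability tending to $1$, between $B_q$ and $B_p$. Condition further on the rhombi which do not meet the interior of $\Pi_N$. By Lemma~\ref{lem:local}, the remaining rhombi form a uniformly random tiling of their union, which is $\Pi_N$ with some unit triangles attached.

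By~\eqref{eq:lln} for $B$, the rescaled boundary heights of this union converge in probability to $H$. The restriction of $H$ to the limiting hexagon is the maximizer for its own boundary values, since otherwise $H$ could be improved. We apply Theorem~\ref{thm:known}(ii), after realizing the convergence of the boundary heights almost surely. It follows that $B$, seen from $v_N$, converges in distribution to $\mu_\rho$.

\subsection{The reflected walks forget their starting points}\label{sec:b2}
Sample a tiling from $\mu_\rho$, and take two consecutive paths $Z^-<Z^+$ together with independent coins. We claim that, almost surely, there are arbitrarily early time intervals during which all solutions of~\eqref{eq:walk} merge.

Let $g=Z^+-Z^-$, and suppose that
\begin{equation}\label{eq:gap}
g(s)+g(s+K)\le K.
\end{equation}
Then one of the numbers $Z^+(s+K)-Z^-(s)$ and $Z^+(s)-Z^-(s+K)$ is at most $K/2$. In the first case, $K$ consecutive coins $+\frac12$ bring every walk to $Z^+(s+K)-\frac12$. In the second case, $K$ coins $-\frac12$ bring every walk to $Z^-(s+K)+\frac12$.

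Now condition $\mu_\rho$ on a given point being occupied, and let $Z^-$ be the path through it. Sending each occupied point to its successor on its path is a bijection which commutes with translations. It therefore preserves the conditioned measure, and $g$ is a stationary sequence. So~\eqref{eq:gap} has probability at least $1-2\PP(g(0)>K/2)$ for every $s$. With at least this probability, it holds for infinitely many negative $s$. Letting $K\to\infty$, we see that almost surely this happens for some $K$. The claim now follows from the second Borel--Cantelli lemma, applied to the coins.

Whether $E\subseteq A$ is decided by the walks in the finitely many gaps of $B$ which contain a site of $E$. Consider the event that, in each of these gaps, all walks started at time $-r$ merge before the earliest time occurring in $E$. On this event, the event on the right of~\eqref{eq:square} is determined by the paths of $B$ near $v_N$ and by their coins, during the times $[-r,r]$. By Section~\ref{sec:b1} and Lemma~\ref{lem:local}, these data have a limit law which depends only on $\rho$. By the claim, the limiting probability of the merging event tends to $1$ as $r\to\infty$. Hence~\eqref{eq:square} converges, and the limit depends only on $E$ and $\rho$.

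\subsection{The correlations of $\nu_\rho$ are the Pfaffians~\eqref{eq:Pf}}\label{sec:b3}
Let $L$ and $n$ be even, with $L\to\infty$ and $n/L\to\rho$. Consider $n$ nonintersecting paths during the times $[-L,0]$ on the cylinder where $x$ is taken modulo $L$. The end points are free, and the starting points $x_1,\dots,x_n$ carry the weight $\prod_{i<j}|\sin(\pi(x_i-x_j)/L)|$. Let $\nu$ be a subsequential local limit of these measures. We show that $\nu$ has the correlations~\eqref{eq:Pf}, and then that $\nu=\nu_\rho$.

We work with functions satisfying $f(x+L)=-f(x)$. Since $n$ is even, this sign cancels the sign of a cyclic shift of the paths in the Lindstr\"om--Gessel--Viennot determinant. A basis is formed by the $e^{\mathrm i\theta x}$, where $\theta\in(-\pi,\pi)$ is an odd multiple of $\pi/L$. Let $P$ be the projection onto the $n$ basis functions with $|\theta|<\pi n/L$, and let $\phi$ be the matrix having them as rows. The starting weights are proportional to the maximal minors of $\phi$. The matrix $Q$ of one step has eigenvalues $c(\theta)$. The matrix $\epsilon(x,x')=\sgn(x'-x)$ has eigenvalues $\sum_{r=1}^{L-1}e^{\mathrm i\theta r}=\mathrm i\cot(\theta/2)$.

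Give each occupied site $u$ the extra weight $1+g(u)$. The total weight is then proportional to the sum of the maximal minors of
\[
U=\phi\,(1+g_{-L})\,Q\,(1+g_{-L+1})\cdots Q\,(1+g_0),
\]
where $g_t$ is the diagonal matrix of the values of $g$ in column $t$. This sum is $\Pf(U\epsilon U^t)$ (see~\cite{Ste}), so its square is $\det(U\epsilon U^t)$. The latter involves a chain of matrices $W_1,W_2,\ldots=Q,\dots,Q,\epsilon,Q,\dots,Q$ which passes through each column twice. By the Eynard--Mehta theorem (see~\cite{BoR}),
\[
\Big(\EE\prod_{u\text{ occupied}}(1+g(u))\Big)^2=\det(1+gK).
\]
As all $W_j$ are diagonal in our basis, the block of $K$ between positions $j$ and $j'$ of the chain is $W_j\cdots W_{j'-1}(P-1)$ for $j<j'$, and $(W_{j'}\cdots W_{j-1})^{-1}P$ for $j\ge j'$. Separating the two halves of the chain, we obtain
\[
K=\begin{pmatrix}S&-I\\-D&S^t\end{pmatrix},\qquad
K\begin{pmatrix}0&1\\-1&0\end{pmatrix}=\begin{pmatrix}I&S\\-S^t&-D\end{pmatrix},
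\]
with the integrals in~\eqref{eq:kernel} replaced by Riemann sums. The second matrix is skew-symmetric. Thus $\det(1+gK)$ is the square of the sum, over all sets $\{u_1,\dots,u_m\}$, of $g(u_1)\cdots g(u_m)$ times the Pfaffian~\eqref{eq:Pf}. Both square roots are polynomials in $g$ with constant term $1$, so they are equal. Letting $L\to\infty$ gives~\eqref{eq:Pf} for $\nu$.

Next we check that the height function $h$ of $\nu$ has the expected slope. Put $c_0=c(\pi\rho)$, and multiply $I$, $D$ and $S$ by $c_0^{-s-s'}$, $c_0^{s+s'}$ and $c_0^{s'-s}$, respectively. This leaves~\eqref{eq:Pf} unchanged. Each integrand becomes a sine or cosine times a monotone function which is bounded uniformly in $s$ and $s'$. So all entries are $O(1/(1+|r|))$. Consequently, for any function of the occupation of a bounded window, the average over $m$ vertical translates converges to its mean in $L^1$ as $m\to\infty$, uniformly in the position of the window.

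The steps between two columns form a matching of the zigzag line through their sites, whose unmatched points are the vacant sites. So the presence of a step is determined by the occupation up to the nearest vacant site, and the same law of large numbers holds for steps. A site is occupied with probability $S(u,u)=\rho$. Since $\nu$ is invariant under vertical translations and under $x\mapsto-x$, each step has probability $\rho/2$. Hence the increment of $h+\rho x$ along any lattice edge, averaged over $m$ vertical translates, tends to $0$ in $L^1$, uniformly in the edge. Summing along lattice paths, we get $h(t,x)=-\rho x+o(N)$ in probability within distance $O(N)$ of the origin.

Finally, take the lattice triangle of side $2N+1$ whose base lies on $\ell$ and is centered at the origin. The rhombi meeting its interior, together with their mirror images, form a symmetric region. Given all other rhombi, they are under $\nu$ a uniformly random vertically symmetric tiling of that region. These regions converge in probability. Their limit shape is $-\rho x$, since a linear function is the maximizer for its boundary values by concavity. By Sections~\ref{sec:b1} and~\ref{sec:b2}, we conclude that $\nu=\nu_\rho$. \qed

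\section{Proof of Theorem~\ref{thm:edge}}\label{sec:edge}

We may assume that the $\tau_N$ are integers. We drop the index $N$ and write $\widehat Z(t)=\sqrt{8/\tau}\,(Z(t\tau)-y)$. Let $\Delta$ be a cone with its base centered at $y$ whose size, divided by $\tau$, tends to infinity. Let $\mathcal A_1>\mathcal A_2>\cdots$ be the Airy line ensemble~\cite{CH}, so that $\mathcal A_i(t)$ has the law of $\fa_i^{(2)}$, and put $\mathcal L_i(t)=\mathcal A_i(t)-t^2$.

In Section~\ref{sec:e1} we bound the path $A_1$, which is not covered by Lemma~\ref{lem:compare}. In Section~\ref{sec:e2} we show that $\widehat B$ converges to $\mathcal L$. In Section~\ref{sec:e3} we deduce that the limit of $\widehat X(0)$ is the same for all sequences of regions, and in Section~\ref{sec:e4} we identify it.

\subsection{$\widehat A_1(t)+t^2$ is bounded above in probability}\label{sec:e1}
Let $(t,x)\in\Delta$, with paths $1$ and $2$ present in column $t$. For $X\in\F$, let $n_X$ be the number of long paths with $X_i(t)\ge x$. The number of short paths with this property does not depend on $X$. So, by Proposition~\ref{prop:coupling}, $n_A+n_C$ has the same law as $n_X+n_{X'}$. Using Lemma~\ref{lem:compare}, we get
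\begin{align*}
\PP(X_1(t)\ge x)^2&\le\PP(n_A+n_C\ge2)\\
&\le\PP(A_2(t)\ge x)+\PP(C_1(t)\ge x)\le2\,\PP(Y_1(t)\ge x).
\end{align*}
Therefore
\begin{equation}\label{eq:top}
\PP(A_1(t)\ge x)\le\PP(n_X+n_{X'}\ge1)\le\sqrt{8\,\PP(Y_1(t)\ge x)}.
\end{equation}

\subsection{$\widehat B$ converges to $\mathcal L$}\label{sec:e2}
We need the following combination of two known results.

\begin{lem}[\cite{DFF,AH2}]\label{lem:airy}
Let $\tau_N,T_N,k_N\to\infty$. Let $Z_1>\dots>Z_{k_N}$ be random paths on $[-T_N\tau_N,T_N\tau_N]$ which, given their end points and the lowest path, are uniformly distributed subject to nonintersection. Suppose that
\[
\lim_{K\to\infty}\ \sup_{t\in\mathbb R}\ \limsup_{N\to\infty}\ \PP\big(|\widehat Z_1(t)+t^2|>K\big)=0.
\]
Then $\widehat Z$ is tight for locally uniform convergence, and every limit point has the form $\mathcal L_i(t)+\lambda t+\mu$, with random variables $\lambda$ and $\mu$ which do not depend on $i$.
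\end{lem}

Tightness, and the Brownian Gibbs property of the limit points of $\widehat Z/\sqrt2$, are given by \cite[Theorem~1.1]{DFF}, in the version for a fixed number of curves in Section~2.3 of that paper. (There the time scale is a power of the index. To reduce to that case, pass to a subsequence along which $\tau_N$ increases, use $\tau_N$ as the index, and fill in the missing indices with the hexagons of Section~\ref{sec:e4}.) The form of the limit points is the main theorem of~\cite{AH2}.

By~\eqref{eq:hyp}, \eqref{eq:top} and Lemma~\ref{lem:compare}, the variables $\widehat A_i(t)$, $\widehat B_i(t)$ and $\widehat C_i(t)$ are tight for fixed $i$ and $t$. So the event $\Omega$ of Lemma~\ref{lem:local}, with $p=1$, with $q$ fixed and with $T$ a fixed multiple of $\tau$, has probability tending to $1$. This remains true if $q$ and $T/\tau$ tend to infinity slowly enough. We make such a choice and condition on $\Omega$. By Lemmas~\ref{lem:compare} and~\ref{lem:local}, Lemma~\ref{lem:airy} then applies to $B$.

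For any limit point, Lemma~\ref{lem:compare} and~\eqref{eq:hyp} give
\[
\fa^{(2)}_{i+1}\preceq\mathcal A_i(t)+\lambda t+\mu\preceq\fa_i^{(2)}.
\]
As $i\to\infty$, we have $\fa_i^{(2)}+(3\pi i/2)^{2/3}\to0$ in probability~\cite{Sos}. Since $(i+1)^{2/3}-i^{2/3}\to0$, it follows that $\lambda t+\mu=0$ almost surely for each $t$. Hence $\widehat B$ converges to $\mathcal L$.

\subsection{The limit of $\widehat X(0)$ does not depend on the regions}\label{sec:e3}
By Lemma~\ref{lem:local}, $A_i$ is a reflected walk whose coins are independent of $B$. Let $W_i$ be the walk with these coins as increments and with $W_i(0)=0$. Put
\[
z=A_i-W_i,\qquad l=B_i+\hf-W_i,\qquad u=B_{i-1}-\hf-W_i.
\]
Then~\eqref{eq:walk} reads $z(t+1)=\min\{u(t+1),\max\{l(t+1),z(t)\}\}$. Iterating from time $-K\tau$, we obtain
\begin{equation}\label{eq:skor}
A_i(0)=\max\Big\{\eta,\ \max_{-K\tau<s\le0}\min\big\{l(s),\min_{s\le r\le0}u(r)\big\}\Big\},\qquad\eta\le z(-K\tau).
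\end{equation}
By~\eqref{eq:top} and~\eqref{eq:hyp}, $\widehat z(-K)$ is at most $-K^2+O(\sqrt K)$ in probability. The term $s=0$ in~\eqref{eq:skor} equals $l(0)$, and $\widehat l(0)$ is tight. So $\eta$ can be omitted, with a probability which tends to $1$ as $N\to\infty$ and then $K\to\infty$.

What remains of~\eqref{eq:skor} is a continuous function of $B_{i-1}$, $B_i$ and $W_i$. By Section~\ref{sec:e2} and Donsker's theorem, the variables $\widehat C_i(0)$ and $\widehat A_i(0)$ converge jointly to $\mathcal L_i(0)$ and
\[
\Psi_i=\sup_{s\le0}\ \min\Big\{\mathcal L_i(s)-\mathcal W_i(s),\ \min_{s\le r\le0}\big(\mathcal L_{i-1}(r)-\mathcal W_i(r)\big)\Big\}.
\]
Here $\mathcal L_0=\infty$, and the $\mathcal W_i$ are Brownian motions of variance $2|s|$, independent of each other and of $\mathcal L$.

Let $f\ge0$ be bounded and continuous and vanish on a left half-line. Since $\Psi_{i+1}\le\mathcal L_i(0)\to-\infty$ as $i\to\infty$, Proposition~\ref{prop:coupling} yields
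\begin{equation}\label{eq:laplace}
\Big(\EE\,e^{-\sum_if(\widehat X_i(0))}\Big)^2\longrightarrow\EE\,e^{-\sum_i(f(\Psi_i)+f(\mathcal L_i(0)))}.
\end{equation}
The right-hand side does not depend on the regions. These Laplace functionals govern the convergence of point processes on $(-\infty,\infty]$, and hence that of their largest points. It therefore suffices to prove the theorem for one sequence of regions which satisfies its hypotheses.

\subsection{The theorem holds for flat hexagons}\label{sec:e4}
We use the diffusive limit of nonintersecting walks, as in~\cite{KT}. Consider $n$ paths which start at adjacent sites, centered at height $0$, and reach $z_1>\dots>z_n$ after $m$ steps. The number of nonintersecting families is (see e.g.~\cite{KGV}) a factor depending only on $m$ and $n$, times
\[
\prod_{i<j}(z_i-z_j)\prod_{i=1}^n\binom{m+n-1}{z_i+(m+n-1)/2}.
\]
Take the hexagon with vertical sides $n$ and other sides $M$, and let $M\to\infty$ with $n$ fixed. By Stirling's formula, $2X(0)/\sqrt M$ converges to the law~\eqref{eq:gauss} with $\beta=1$. Likewise $2Y(sM)/\sqrt{M(1-s^2)}$ converges to~\eqref{eq:gauss} with $\beta=2$, uniformly for $|s|\le\frac12$.

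Now let $n\to\infty$ slowly enough compared with $M$, and put $\tau=Mn^{-1/3}$ and $y=\sqrt{Mn/2}$. Then $\widehat Y_i(t)$ has the same limit as
\[
\sqrt2\,n^{1/6}\Big(w_i\sqrt{1-t^2n^{-2/3}}-\sqrt{2n}\Big)
\]
with $\beta=2$, namely $\fa_i^{(2)}-t^2$. The distance from $(0,y)$ to the boundary is of order $M$. So the hypotheses of the theorem hold. Finally, the $\widehat X_i(0)$ have the same joint limit as the variables $\sqrt2\,n^{1/6}(w_i-\sqrt{2n})$ with $\beta=1$, namely the $\fa_i^{(1)}$. \qed

\section{Reflected walks: Proofs of Lemmas~\ref{lem:compare} and~\ref{lem:local}}\label{sec:aux}

In Proposition~\ref{prop:coupling} we summed over $B$, working from right to left. We now sum over $A$, working from left to right.

\subsection{The weight of $(B,C)$ decreases with $B$}\label{sec:weight}
Fix $B$ and $C$ with $B+\frac12,C\in\F$ which satisfy (c). Choose a coin $\xi_{i,t}\in\{\pm\frac12\}$ for each slot. Define $A$ by $A_i(t_i)=\lo_i(t_i)$ and by the rule~\eqref{eq:walk}, with barriers $B_i$ and $B_\up$.

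We claim that the triple is admissible as soon as $A\le\hi$. Suppose that (b) holds in column $t$. Then the paths with a slot at time $t$ make steps $\pm\frac12$, and satisfy (b) among themselves in column $t+1$. If path $j$ starts in column $t+1$, then in that column $A_j=B_j+\frac12=\lo_j=\hi_j$. Hence $A_j<\lo_i-\frac12\le B_i$ if path $i$ is above path $j$, and $A_i\le\hi_i<B_j$ if it is below. By induction, (b) holds everywhere. So $A$ is ordered and $A\ge B+\frac12\ge\lo$, and $A\in\F$ by~\eqref{eq:F}.

Conversely, in an admissible triple $\alpha$ is the number of forced steps of $A$. So the triple arises from exactly $2^\alpha$ choices of the coins. The probability of $(B,C)$ is thus proportional to
\[
\omega(B)=\sum_{\xi\,:\,A\le\hi}2^\gamma.
\]
For fixed coins, $A$ is a weakly increasing function of $B$. Moreover, $\gamma$ counts the slots with $B_i(t+1)\le\lo_i(t)-1$ and $A_\dn(t)\le\lo_i(t)-2$. Hence $\omega$ is weakly decreasing in $B$.

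\subsection{Proof of Lemma~\ref{lem:compare}}
We use Holley's inequality~\cite{Hol}, in the form which follows from the four functions theorem~\cite{AD}. It says that two probability measures on a finite distributive lattice satisfy $\pi_1\preceq\pi_2$ if
\begin{equation}\label{eq:holley}
\pi_1(a\wedge b)\,\pi_2(a\vee b)\ge\pi_1(a)\,\pi_2(b)\qquad\text{for all }a,b.
\end{equation}
Encode $(B,C)$ by the vector $a$ formed by $C$ and the numbers $B_i(t+1)$, one for each slot $(i,t)$. Encode an unrestricted tiling $(Y,Y')$ by the vector $b$ formed by $Y'$ and the numbers $Y_i(t)$. Note the shift in time. Let $\pi_1$ and $\pi_2$ be the laws of these vectors. We claim that $a\wedge b$ again encodes a pair as in Section~\ref{sec:weight}, and that $a\vee b$ again encodes a tiling.

For every slot we have
\[
B_i(t+1)\le\hi_i(t)\qquad\text{and}\qquad Y_i(t)\ge\lo_i(t+1)-\hf.
\]
So the bounds in~\eqref{eq:F} are preserved. The same inequalities show that $B_i(t+1)\le Y_i(t)$ for the first slot of every path and for the last slot of every short path. These coordinates do not change, so the paths still reach their prescribed end points. Elsewhere we take the minimum and the maximum of two paths, which are again paths. This includes the passage through $\ell$, by (c) and because $Y(0)=Y'(0)$. Finally, the minimum and the maximum preserve the order of two paths which both have a coordinate in a given column. A value which is not a coordinate is a starting point of $B$ or the end of a short path of $Y$, and there the order follows from the bounds. This proves the claim.

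Since $\omega$ is decreasing and $\pi_2$ is uniform, \eqref{eq:holley} holds. Therefore $C_i(t)\preceq Y_i(t)$, and $B_i(t)\preceq Y_i(t-1)\le Y_i(t)+\frac12$ for $t>t_i$. For $t=t_i$ we have $B_i(t)<Y_i(t)$ trivially. Together with (b), this gives
\[
C_i(t)\preceq Y_i(t),\qquad A_{i+1}(t)\le B_i(t)-\hf\preceq Y_i(t).
\]
Reflect $R$ in a horizontal line. This preserves the law in Lemma~\ref{lem:switch} and exchanges the roles of $A$ and $C$. The bounds on $C_i$ and $A_{i+1}$ turn into $A_i(t)\succeq Y_i(t)$ and $C_i(t)\succeq Y_{i+1}(t)$. Lastly, $B_i(t)-\frac12\ge A_{i+1}(t)\succeq Y_{i+1}(t)$. \qed

\subsection{Proof of Lemma~\ref{lem:local}}
Write $G=B+\frac12$. We first show that, in any admissible triple,
\begin{equation}\label{eq:nocontact}
\begin{gathered}
\text{if $G_i$ has an up step inside $\Delta$ ending at time $s$,}\\
\text{then no slot $(i,t)$ with $t\ge s$ contributes to $\gamma$.}
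\end{gathered}
\end{equation}
Suppose that $(i,t)$ does contribute. For $s\le r\le t$, consider the following statement: $\lo_i(r)=G_i(r)$, the path $\lo_i$ leaves column $r$ by a down step, and the site $(r,G_i(r)-1)$ is vacant in $\lo$.

For $r=t$, the first two parts follow from $G_i(t+1)=\lo_i(t)-\frac12$ and $G\ge\lo$. The site in the third part is interior to $R$, so a path through it would be path $\dn$. This is impossible, since $\lo_\dn(t)\le A_\dn(t)\le G_i(t)-2$.

Suppose that the statement holds for $r$. Then $\lo_i$ enters column $r$ by a down step, because otherwise $\lo_i(r)$ could be lowered by one unit. As $G\ge\lo$, the path $G_i$ makes the same step, and so $r>s$. The site $(r-1,G_i(r-1)-1)$ is vacant in $\lo$, since a path through it could not be continued. So the statement holds for $r-1$. On reaching $r=s$ we have a contradiction, which proves~\eqref{eq:nocontact}.

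Now fix the data in $\G$, with $\Omega$ holding. Choose any values~\eqref{eq:free} such that all $A_i$ and $B_i$ are paths, $B_{p-1}>B_p>\dots>B_{q+1}$, and $B_i<A_i<B_{i-1}$ for $p\le i\le q+1$. The modified parts of $A$, $G$ and $C$ start in $\Delta$, and so stay in $\Delta$. They are thus on the correct side of all short paths. The other long paths of $A$ and $B$ are separated from them by $B_{p-1}$ and $B_{q+1}$. Hence these choices are exactly the admissible ones.

It remains to examine the weight. In the range~\eqref{eq:free}, the upper neighbor of a long path $i\ge2$ is path $i-1$. If $p=1$, then path $1$ may have an upper neighbor $j$, which is short. In that case $G_j(t+1)$ lies above $\Delta$, while $(t+1,A_1(t)+\frac12)\in\Delta$. So $A_1(t)<B_j(t+1)$ for every choice, and the contribution of the slot $(j,t)$ to $\alpha+\gamma$ is constant. By~\eqref{eq:nocontact}, no other slot affected by~\eqref{eq:free} contributes to $\gamma$.

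The weight is therefore a constant times $2$ to the number of forced steps of $A_p,\dots,A_{q+1}$ in $[-T,0]$. Up to another constant, this is the probability that independent reflected walks follow these paths. Its sum over $A_p,\dots,A_{q+1}$ does not depend on $B_p,\dots,B_q$. Both assertions follow. \qed

\section{Proofs of Corollaries~\ref{cor:one} and~\ref{cor:polygon}}\label{sec:cor}

\noindent\textit{Proof of Corollary~\ref{cor:one}.}
We saw in Section~\ref{sec:b3} that under $\nu_\rho$ each site is occupied with probability $\rho$, and each step is present with probability $\rho/2$. The same is true under $\mu_\rho$, which is the limit for unrestricted tilings by Theorem~\ref{thm:known}(ii).

Put $\sigma=\sin(\pi\rho)/\pi$. For $u=(0,0)$ and $u'=(0,1)$, the integrals~\eqref{eq:kernel} are $S=\sigma$, $I=1-\rho-\sigma$ and $D=\rho-\sigma$. By~\eqref{eq:Pf}, both sites are occupied with probability $\rho^2-S^2+ID=\rho-\sigma$. So both are vacant with probability $1-\rho-\sigma$. Under $\mu_\rho$, the vacant sites in a column form the discrete sine process of density $1-\rho$, which gives $(1-\rho)^2-\sigma^2$. \qed

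\medskip
\noindent\textit{Proof of Corollary~\ref{cor:polygon}.}
The main theorem of~\cite{AH1} applies at every point of the arctic curve of a generic polygon which is not a cusp, and where the tangent is not in a lattice direction. It states that the paths next to the frozen region, rescaled according to the slope and curvature there, converge to the ensemble $\mathcal L$. At $(0,y_0)$ the tangent is horizontal, which is not a lattice direction. The limit shape is constant on $\ell$ above this point, so the paths in question are $Y_1,Y_2,\dots$. Thus~\eqref{eq:hyp} holds with $y_N=Ny_0$ and $\tau_N=\frac12(N/\kappa)^{2/3}$.

The distance from $(0,y_N)$ to the boundary is of order $N$, so Theorem~\ref{thm:edge} applies, and $\sqrt{8/\tau_N}=4(\kappa/N)^{1/3}$. For the hexagon, the arctic curve is the inscribed ellipse $t^2/a^2+x^2/y_0^2=1$ with $y_0=\frac12\sqrt{b(2a+b)}$ (see~\cite{CLP}), whence $\kappa=y_0/(2a^2)$. \qed

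\end{document}
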